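# Exact weights beat the average case: AC⁰ lower bounds for Clique and subgraph isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that constant-depth circuits for k-Clique need n^{⌈k/2⌉−o(1)} gates. This doubles the exponent of Rossman's 2008 bound, which is tight on Erdős–Rényi graphs. We also prove the conjectured n^{Ω(treewidth)} lower bound for colored subgraph isomorphism on a class of patterns that contains all abelian Cayley graphs. These include the hypercubes, for which the conjecture is false on average. For arbitrary patterns we improve the exponent from Ω(tw/log tw) to Ω(tw/√log tw). Together, the last two results determine the largest possible ratio between the worst-case and average-case exponents, up to a constant factor. All results are unconditional.

## 1. Introduction

Fix a graph H=(V,E) with k vertices and no isolated vertices. An input to SUB(H) is a graph on V×[n]. The question is whether there are indices (i_v) such that (u,i_u) and (v,i_v) are adjacent for every uv∈E.

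Circuits have NOT gates and unbounded fan-in AND and OR gates. Size is the number of gates, including inputs. Let **e(H)** be the infimum of the γ for which SUB(H) has constant-depth circuits of size O(n^γ). Trivially e(H)≥2. It is known that e(H)≤tw(H)+1, where tw is treewidth [AYZ, Am].

### Previous results

- Rossman [Ro] proved that k-Clique needs constant-depth circuits of size ω(n^{k/4}). Amano [Am] showed that n^{k/4+O(1)} suffices on random graphs.
- Li, Razborov and Rossman [LRR] defined a parameter κ(H), recalled in Section 5, and proved e(H) ≥ κ(H) ≥ Ω(tw(H)/log tw(H)). The conjecture e(H)=Ω(tw(H)) is the AC⁰ form of Marx's conjecture that one cannot beat treewidth [Ma].
- Rosenthal [Rs] proved that κ(H) is the average-case exponent, up to an additive constant, for the threshold random graphs of [LRR]. He showed that κ(K_k)=k/4+O(1). For the hypercube Q_d he showed that κ(Q_d)=Θ(2^d/d), although tw(Q_d)=Θ(2^d/√d).

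To my knowledge, these remain the best bounds for graph patterns with exponents independent of the depth. They leave a basic question open. **Is the worst case substantially harder than the average case?** In particular, can the coefficient 1/4 be improved for Clique, and do hypercubes beat treewidth in the worst case too?

### New results

**Theorem 1.** For every fixed k≥3 and every fixed depth, circuits deciding whether an n-vertex graph has a k-clique have size at least n^{⌈k/2⌉−o(1)}.

Let a finite group act on V from the right, and let Σ be a subset of the group that is closed under inverses and conjugation. Join distinct u,v∈V whenever v=us for some s∈Σ. Call the result a *normal Schreier graph*. Examples include Johnson graphs and all Cayley graphs of abelian groups, such as hypercubes, Hamming graphs and tori.

**Theorem 2.** Every normal Schreier graph H without isolated vertices satisfies e(H) ≥ tw(H)/27. In particular, e(Q_d)=Θ(2^d/√d).

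**Theorem 3.** Every H of treewidth t≥2 satisfies e(H) ≥ κ(H) ≥ Ω(t/√log t).

The bound on κ is optimal, by Rosenthal's result for hypercubes. Combining Theorems 2 and 3 with e(H)≤tw(H)+1 answers the question above.

**Corollary.** Every H of treewidth t≥2 satisfies e(H)/κ(H)=O(√log t). Hypercubes attain this order of growth.

### Method and credit

The starting point is the work of Abboud and Lewi [AL]. They embed k-SUM in the weights of a pattern, and they use one exact-weight condition to enforce relations between vertices that need not be adjacent. We use one such condition to enforce an entire linear system on vertex labels.

Our total weight is a sum of squares, which keeps the weights small enough to remove. This device goes back to Behrend, and Abboud, Lewi and Williams [ALW] used it to reduce k-SUM to k-Clique. The resulting random graphs have dependent edges, so the average-case upper bounds do not apply. We analyze them by adapting Rossman's planting and sensitivity method [Ro].

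Two recent preprints treat related problems. One transfers AC⁰ lower bounds from SUB(H) to k-SUM, k-XOR and k-OV [P1]. The other concerns hypercliques and Orthogonal Vectors [P2]. Our proof of Theorem 1 implicitly gives a lower bound for a vector form of k-SUM. I have not compared that intermediate bound with the full text of [P2], and I claim no priority for it.

## 2. Lower bounds from quadratic forms

A *quadratic system on H* consists of b real coordinates for each vertex, together with a nonzero positive semidefinite integer matrix M on these bk coordinates. We require the block M_{uv} to vanish whenever u and v are distinct and nonadjacent.

For S⊆V, let r(S) be the dimension of the projection of ker M onto the coordinates belonging to S. Put

β = r(V)/k,  α = b−β > 0,  Δ(S) = r(S) − β|S|.

**Theorem 4.** Suppose Δ(S)≥0 for every S⊆V. Let T⊆V, let a be an integer with 3≤a≤|T|, and set

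Δ* = min { Δ(S) : S⊆V, a ≤ |S∩T| ≤ 2a−2 }.

Then circuits of any fixed depth for SUB(H) have size at least n^{Δ*/α−o(1)}.

**Proof of Theorem 1 from Theorem 4.** For k≤4 the bound follows by counting inputs. For k≥5, take H=K_k, b=1, and the quadratic form (x_1+⋯+x_k)². Then

r(S)=min(|S|,k−1),  β=1−1/k,  α=1/k.

Hence Δ(V)=0, and Δ(S)=|S|/k for every proper subset S. Take T=V and a=⌈k/2⌉. Since 2a−2<k, we get Δ*/α=⌈k/2⌉. Finally, SUB(K_k) with parts of size ⌊n/k⌋ is a restriction of k-Clique on n vertices. ∎

## 3. Proof of Theorem 4

### 3.1 Two lemmas about circuits

Let f be a function on the subsets of V. Write Dep(f) for the set of v such that f(W)≠f(W∪{v}) for some W. Then f(W)=f(W∩Dep(f)) for all W.

Write f|S for the restriction of f to subsets of S. Call S **full** for f if Dep(f|S)=S. The empty set is full. For every U, the set Dep(f|U) is full and contains every full subset of U.

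**Lemma 5.** Let c_1,…,c_m be Boolean functions on the subsets of V, each satisfying |Dep(c_j)∩T|<a. Let φ(W) be the least j with c_j(W)=1, or m+1 if there is none. If |Dep(φ)∩T|≥a, then φ has a full set S with a≤|S∩T|≤2a−2.

*Proof.* Let J be full for φ, with |J∩T|<a. Since Dep(φ)⊄J, some W satisfies φ(W)≠φ(W∩J). Let j≤m be the smaller of these two values. Put U=J∪Dep(c_j) and W′=W∩U, so that c_j(W′)=c_j(W).

- If j=φ(W∩J)<φ(W), then c_j(W′)=0, so φ(W′)≠j.
- If j=φ(W)<φ(W∩J), then c_j(W′)=1, so φ(W′)≤j.

In both cases φ(W′)≠φ(W∩J)=φ(W′∩J). Thus J′=Dep(φ|U) is a full set strictly containing J. Also |J′∩T|≤|U∩T|≤2a−2. Start with J=∅ and repeat until the set has at least a elements of T. ∎

We use Håstad's switching lemma [Hå] in the following form. There is an absolute constant C with this property. Take a DNF or CNF of width at most τ. Independently leave each variable free with probability 1/(Cτ), and otherwise fix it uniformly. Then the restricted function has a decision tree of depth at most τ, except with probability at most 2^{−τ}.

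**Lemma 6.** Consider Boolean variables z_{v,i}, for (v,i)∈V×[n]. Let Φ(z) be the list of values of O(log n) gates in a circuit of constant depth and size n^{O(1)}. Each input of this circuit may be any function of at most two variables.

Choose z and indices (i_v) independently and uniformly. Let z^W be z with the bits (v,i_v), v∈W, flipped. Then for every S⊆V,

Pr[ S is full for W↦Φ(z^W) ] ≤ (log n)^{O(1)} n^{−|S|}.

The implied constant depends only on k and on the bounds for depth, size and number of outputs.

*Proof.* Let the circuit have depth ℓ and size s. Choose τ=O(log n) with τ≥2 and s2^{−τ}≤n^{−k}, and put p=(Cτ)^{−ℓ}. Independently of z, put each variable in a set R with probability p. Fix the variables outside R according to z.

This restriction is distributed as a composition of ℓ restrictions of the kind in the switching lemma. An OR or AND of depth-τ decision trees is a DNF or CNF of width τ. Applying the lemma layer by layer shows that, except with probability n^{−k}, every gate has a decision tree of depth at most τ. In that case the restricted Φ has a decision tree of depth τ′=O(log² n).

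Let F(z) count the tuples (i_v)_{v∈S} that make S full. Identify each tuple with its set I of variables. Suppose the tree for Φ exists, and consider a counted set I⊆R.

For every J⊊I, the tree queries a variable of I∖J on at least one input obtained from z by flipping a subset of J. Otherwise, additionally flipping variables of I∖J would never change the output, contradicting fullness. So I can be listed in an order in which each variable has at most 2^kτ′ possibilities, given the earlier ones. There are therefore at most (2^kτ′)^k counted sets inside R.

Each counted set lies inside R with probability p^{|S|}. Hence

p^{|S|} E[F(z)] ≤ (2^kτ′)^k + n^{|S|}·n^{−k}.

Thus E[F(z)]≤(log n)^{O(1)}. Divide by n^{|S|}. ∎

### 3.2 Enforcing the linear system with weights

Fix ε>0 and an integer D>2|E|/ε. Given n, let Q be the least positive integer such that N=(2Q+1)^D satisfies N^α≥n log n. Then N^α=n^{1+o(1)}. In the rest of this section, implied constants may depend on H, M, D and the depth.

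A *label* is a b×D integer matrix with entries in [−Q,Q]. There are N^b labels. A tuple x=(x_v) of labels forms a bk×D matrix, with columns x^1,…,x^D. Call x a *solution* if every column lies in ker M.

Since ker M has a basis of integer vectors, there are Ω(N^{r(V)}) solutions. An affine subspace of dimension j has at most (2Q+1)^j integer points with coordinates in [−Q,Q], because some j coordinates determine the point. Consequently,

(1) for any prescribed labels on S, at most N^{r(V)−r(S)} solutions have those labels.

By the support condition on M, we can write

Σ_{j=1}^D (x^j)ᵀMx^j = Σ_{uv∈E} w_{uv}(x_u,x_v).

Here the term of each diagonal block M_{vv} is assigned to one edge incident with v. Every weight w_{uv} is an integer of magnitude O(Q²). Since M is positive semidefinite, **the total weight is zero exactly when x is a solution.**

There are only O(Q^{2|E|}) possible vectors of edge weights. Let (c_{uv}) be the most frequent vector among solutions, and let Y be the set of solutions having that vector. Then Σc_{uv}=0 and, for large n,

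(2) |Y| ≥ N^{r(V)−ε}.

An array X=(X_{v,i}) of labels now defines an unweighted graph G(X). For uv∈E, join (u,i) to (v,j) exactly when

w_{uv}(X_{u,i},X_{v,j}) = c_{uv}.

The labels of every copy of H sought by SUB(H) form a solution. Conversely, vertices whose labels form a member of Y span such a copy.

### 3.3 Planting a solution

Choose the following independently and uniformly: an array X, indices (i_v)∈[n]^V, and y∈Y. For W⊆V, let X^W be obtained by replacing X_{v,i_v} with y_v for each v∈W. Each gate g of a circuit for SUB(H) gives a random function W↦g(G(X^W)). The notions Dep and full will refer to these functions.

**Step 1: the output depends on all of V, with probability 1−o(1).**

The graph G(X^V) contains a copy of H. Suppose G(X^W) contains one for some W⊊V. Then for some U⊊V, the labels y_U extend to a solution using one entry of X from each remaining part. By (1), the expected number of such extensions for a fixed U is at most

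n^{k−|U|} · N^{r(V)−r(U)} · N^{−b(k−|U|)} ≤ N^{−Δ(U)}/log n ≤ 1/log n.

Here we used n≤N^α/log n, b−α=β and r(V)=βk. So with probability 1−o(1), the output is 1 at W=V and 0 at every proper subset. Its dependency set is then V.

**Step 2: some gate has a full set of intermediate size.**

For an OR gate g, let φ_g be the index of its first child with value 1. For an AND gate, use the first child with value 0. If there is no such child, use one plus the number of children. The value of φ_g determines the value of g.

Suppose the event of Step 1 holds. Take the first gate g, in a topological order, with |Dep(g)∩T|≥a. An input depends on at most two vertices, and a NOT gate has the same dependency set as its child. So g is an AND or OR gate. By Lemma 5, with the children negated in the AND case, φ_g has a full set S with a≤|S∩T|≤2a−2.

**Step 3: this is unlikely for each fixed g and S.**

We may assume the circuit has size s=n^{O(1)}. The O(log n) binary digits of φ_g can be computed with O(s) extra gates and constant extra depth. To do so, compute the indicator of each possible value, and then take ORs.

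The event that S is full for φ_g depends only on X, (i_v)_{v∈S} and y_S. Suppose first that the labels y_S are independent and uniform. We can generate this experiment as follows. Draw two independent uniform labels for each position (v,i), and let a uniform bit z_{v,i} select X_{v,i}. Let y_v be the unselected label at (v,i_v).

Condition on all these pairs of labels. Every edge of the graph is now a function of two bits, and planting v means flipping z_{v,i_v}. Lemma 6 bounds the probability that S is full by n^{−|S|+o(1)}.

In the actual experiment, (1) and (2) show that each value of y_S has probability at most N^{ε−r(S)}. Under the uniform distribution it has probability N^{−b|S|}. Therefore

Pr[S is full for φ_g] ≤ N^{ε+b|S|−r(S)} · n^{−|S|+o(1)} = N^{ε−Δ(S)+o(1)}.

A union bound over gates and sets, together with Steps 1 and 2, gives

1−o(1) ≤ s·2^k·N^{ε−Δ*+o(1)}.

Hence s≥n^{(Δ*−ε)/α−o(1)}. Since ε>0 was arbitrary, Theorem 4 follows. ∎

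## 4. Proof of Theorem 2

A set T⊆V is *well-linked* if any two subsets A,B⊆T of equal size are joined by |A| vertex-disjoint paths in H. Every graph has a well-linked set of size tw(H) (Reed [Re]; see also [HW]).

We construct a quadratic system on a disjoint union of cubes, and then map the cubes into H.

### 4.1 A quadratic system on cubes

On Q_d, define the signed adjacency matrix

A(x, x⊕e_i) = (−1)^{x_1+⋯+x_{i−1}},

as used by Huang [Hu]. It is symmetric. The two paths across any square have opposite signs, so A²=dI.

Let 𝒞 be a disjoint union of copies of Q_d, and let A now denote the direct sum of these matrices. Let 𝒞_0 and 𝒞_1 be the even and odd vertices, and put B=A[𝒞_1,𝒞_0]. Then BᵀB=BBᵀ=dI. For vectors ξ on 𝒞_0 and η on 𝒞_1, consider

(3) ‖η−Bξ‖² = ‖η‖² − 2ηᵀBξ + d‖ξ‖².

This form is positive semidefinite. Each equation in η=Bξ involves a whole neighborhood, but all cross terms between nonadjacent vertices cancel in (3).

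For a vertex set Z of 𝒞, write Z_i=Z∩𝒞_i. Let ρ(Z) be the dimension of the projection of the kernel onto Z. Parametrize the kernel first by ξ, using η=Bξ, and then by η, using ξ=Bᵀη/d. This gives

ρ(Z) = |Z_0| + rank B[Z_1, 𝒞_0∖Z_0],

ρ(Z) = |Z_1| + rank B[𝒞_1∖Z_1, Z_0].

Adding the two identities yields

(4) ρ(Z) − |Z|/2 = ½ rank A[Z, 𝒞∖Z].

The next lemma uses the design-matrix argument of Barak, Dvir, Wigderson and Yehudayoff [BDWY].

**Lemma 7.** If the edges between Z and 𝒞∖Z contain a matching of size m, then rank A[Z,𝒞∖Z] ≥ m/3.

*Proof.* Let P be the m×m submatrix on the endpoints of the matching, ordered so that its diagonal is nonzero. Two distinct cube vertices have at most two common neighbors. So the supports of two distinct rows of P share at most two columns.

A nonnegative square matrix with positive diagonal can be brought arbitrarily close to doubly stochastic by positive row and column scalings [SK]. Apply this to (P_{ij}²). For any δ∈(0,1), we can thus rescale P, preserving its rank and support, so that every row and column has squared norm in [1−δ,1+δ].

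Put K=PPᵀ. Then tr K≥(1−δ)m. For i≠i′, Cauchy–Schwarz gives K_{ii′}²≤2Σ_j P_{ij}²P_{i′j}². Therefore

tr K² ≤ Σ_i K_{ii}² + 2Σ_j (Σ_i P_{ij}²)² ≤ 3(1+δ)²m.

Now use rank K≥(tr K)²/tr K², and let δ→0. ∎

### 4.2 Mapping cubes into H

Let d=|Σ|. Let 𝒞 contain one copy of Q_d for each pair (v,s)∈V×Σ^d. Define

π(v,s,x) = v·s_1^{x_1}⋯s_d^{x_d}.

For fixed s and x, this is a permutation of V. Hence every fiber of π has size b=(2d)^d, and (s,x) is uniform on each fiber.

Flipping x_i multiplies the image on the right by

g_i = h_i^{−1} s_i^{1−2x_i} h_i,  where h_i = s_{i+1}^{x_{i+1}}⋯s_d^{x_d}.

Since g_i∈Σ, adjacent cube vertices have equal or adjacent images. Moreover, at a uniformly random point of a fiber, g_1,…,g_d are independent and uniform in Σ. To see this, fix x and expose s_d,s_{d−1},…,s_1 in that order. At each step, s_i↦g_i is a bijection of Σ.

**Lemma 8.** For every uv∈E, there is a matching of size at least b/3 between π^{−1}(u) and π^{−1}(v).

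*Proof.* Let λ≥1 be the number of elements of Σ taking u to v. By closure under inverses, the same number take v to u.

In the bipartite graph between the two fibers, the degree of a uniform vertex on either side has distribution Binomial(d,λ/d). So there are bλ edges. Each endpoint of a uniformly random edge has expected degree 1+(d−1)λ/d≤1+λ.

Give the edge pq the weight 1/(deg p+deg q−1). These weights form a fractional matching. By Jensen's inequality, their sum is at least bλ/(1+2λ)≥b/3. In a bipartite graph, the fractional and integral matching numbers agree. ∎

### 4.3 Conclusion

Assign the coordinate of each cube vertex p to the vertex π(p) of H. Then (3) is a quadratic system on H with α=β=b/2. For S⊆V and Z=π^{−1}(S), identity (4) gives

Δ(S)/α = rank A[Z,𝒞∖Z] / b ≥ 0.

Let t=tw(H). If t≤6, the theorem follows from e(H)≥2. Otherwise take a well-linked set T of size t, and put a=⌈t/3⌉≥3.

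Suppose a≤|S∩T|≤2a−2. Then |T∖S|≥t−2a+2≥a, so there are a disjoint paths from S∩T to T∖S. Choosing one crossing edge from each path gives a matching of size a between S and V∖S.

By Lemma 8, this matching lifts to one of size at least ab/3 between Z and 𝒞∖Z. Lemma 7 then gives Δ(S)/α≥a/9≥t/27. Theorem 4 completes the proof. ∎

## 5. Proof of Theorem 3

We recall the definition of κ from [LRR, Rs]. A *threshold weighting* consists of weights σ:V→[0,1] and θ:E→[0,2] such that

Λ(F) = Σ_{v∈V(F)} σ(v) − Σ_{f∈E(F)} θ(f)

is nonnegative for every subgraph F, and Λ(H)=0. A *union sequence* is a sequence of subgraphs ending in H, each of which is a single edge or the union of two earlier members. Then

κ(H) = max over threshold weightings of ( min over union sequences of ( max over members F of Λ(F) ) ).

Li, Razborov and Rossman proved e(H)≥κ(H), so it remains to bound κ. Our argument is in the spirit of expander flows [ARV] and their use for vertex separators [FHL]. We need the following case of the structure theorem of Arora, Rao and Vazirani.

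**Theorem [ARV].** There is an absolute constant c>0 with the following property. Suppose t unit vectors have squared distances that satisfy the triangle inequality and sum to at least 8t²/9 over unordered pairs. Then there are two sets of at least ct of the vectors such that every squared distance between the two sets is at least c/√log t.

Let t=tw(H), and let T be a well-linked set of size t. We may assume t≥7. For 2≤t≤6, give weight 1 to the vertices and edges of one cycle and weight 0 to everything else. This is a threshold weighting in which each edge of the cycle has Λ=1, so κ(H)≥1.

Call S⊆V *balanced* if t/3≤|S∩T|≤2t/3. A *path system* is a union of vertex-disjoint paths in H. Put L=c²t/(4√log t).

**Claim.** For every distribution μ on balanced sets, some path system has at least L edges crossing S∼μ in expectation.

*Proof.* Let dist(u,v) be the probability that S separates u and v. This is a pseudometric on V. Assign to v the unit vector whose coordinate S equals √μ(S) if v∈S, and −√μ(S) otherwise. Squared distances equal 4·dist(u,v).

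Every balanced set separates at least 2t²/9 pairs of T. The ARV theorem therefore gives T_1,T_2⊆T, each of size at least ct, with dist(T_1,T_2)≥c/(4√log t).

By well-linkedness, at least ct disjoint paths join T_1 to T_2. The expected number of crossing edges on each path is at least the distance between its endpoints. Summing over the paths proves the claim. ∎

By the minimax theorem, there is a distribution on path systems such that **every** balanced set is crossed by at least L edges in expectation. Let θ(f) be the probability that the edge f is in the random path system, and put

σ(v) = ½ Σ_{f∋v} θ(f).

Path systems have maximum degree at most two, so σ(v)≤1. For every subgraph F,

Λ(F) = ½ Σ_{v∈V(F)} Σ_{f∋v, f∉E(F)} θ(f).

Thus (σ,θ) is a threshold weighting. Moreover, Λ(F) is at least half the total weight of the edges leaving V(F).

In any union sequence, take the first member F containing at least t/3 vertices of T. Since t/3>2, it is the union of two earlier members, each containing fewer than t/3 such vertices. Hence V(F) is balanced, and Λ(F)≥L/2. Therefore κ(H)≥L/2=Ω(t/√log t). ∎

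## 6. What remains open

We do not determine the exact exponent of Clique, which now satisfies ⌈k/2⌉≤e(K_k)≤k. The conjecture e(H)=Ω(tw(H)) also remains open for general H, with a gap of O(√log tw(H)).
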